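# Planarizations of Near-Optimal Size and Width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how few crossings an efficiently constructed planarization can have, and whether it can also have low width. We show that every bounded-degree graph $G$ excluding a fixed minor can be drawn in polynomial time with $O(\mathrm{cr}(G))$ crossings, so that its planarization has treewidth $O(\mathrm{tw}(G))$. For every individual graph, both bounds are optimal up to constant factors. In particular, the crossing number has a constant-factor approximation on the bounded-degree graphs of every proper minor-closed class.

## 1 Introduction

Placing a dummy vertex on each crossing of a drawing turns a graph $G$ into a planar graph, a *planarization* of $G$. An algorithm that works with this graph in place of $G$ needs it to be small, and often needs it to have low width. The number of dummy vertices is at least the crossing number $\mathrm{cr}(G)$. The treewidth is at least $(\mathrm{tw}(G)-1)/2$: if we orient the edges and replace each dummy vertex by the tails of its two edges, a tree-decomposition of the planarization becomes one of $G$. We would like to find a single planarization that comes close to both bounds.

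Eppstein [10] showed that the second bound is out of reach for unbounded degrees, since planarizing $K_{3,n}$ raises its treewidth from three to $\Omega(n)$. For graphs of bounded degree and bounded treewidth, he constructed planarizations of bounded treewidth with $O(n)$ crossings. That number can be far larger than $\mathrm{cr}(G)$.

Approaching $\mathrm{cr}(G)$ is difficult even when width is ignored. For bounded-degree graphs an approximation ratio of $n^{o(1)}$ is known [7], and cubic graphs admit no approximation scheme unless P = NP [1]. Constant ratios have been obtained for bounded-degree graphs one class at a time:

- planar graphs with one extra edge [15, 2];
- planar graphs with a bounded number of extra edges or vertices [6, 4];
- projective-planar graphs [11];
- graphs on a fixed orientable surface [5].

All of these classes exclude a minor.

Such guarantees differ from worst-case bounds, like the theorem of Wood and Telle [20] that bounded-degree graphs with an excluded minor have crossing number $O(n)$. A worst-case bound can afford a few crossings at every vertex. An approximation algorithm cannot, and it does not know which parts of the graph an optimal drawing leaves uncrossed.

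### 1.1 Terminology

All graphs have bounded degree and may have parallel edges. Constants hidden in a conclusion may depend on those hidden in its hypotheses. "We can find" means in polynomial time.

**Narrow sets.** The boundary $\delta(X)$ consists of the edges with exactly one end in $X$. The set $X$ is *narrow* if $|\delta(X)|=O(1)$. An edge is *inside* $X$ if both its ends belong to $X$.

**Nearly planar graphs.** These are graphs that become planar after deleting $O(1)$ edges. Such edges can be found by exhaustive search.

**Approximable families.** A family of graphs, possibly given with extra structure, is *approximable* if we can draw each member $G$ with $O(\mathrm{cr}(G))$ crossings. We can test planarity first, so $O(\mathrm{cr}(G)+1)$ suffices. Components and blocks can be drawn separately.

**Length.** The length of a curve relative to a drawn graph is the number of times it crosses edges. Curves avoid vertices, except possibly at their ends. The distance between two points is the least length of a curve joining them.

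**Pulling.** To contract a connected set $X$ in a drawing, choose a point on a spanning tree of $G[X]$. Extend the edges of $\delta(X)$ alongside the tree to that point, and erase $G[X]$. The extended edges cross only near old crossings. Thus contracting any number of disjoint narrow connected sets multiplies the number of crossings by $O(1)$. The same operation moves a vertex along a path.

**Threads and trimming.** A *thread* is a path whose inner vertices have degree two. To *trim* $X$, replace $G[X]$ by a spanning forest with the same components. Then repeatedly delete leaves and isolated vertices of the forest that are not ends of edges of $\delta(X)$. If $X$ is narrow, $O(1)$ threads remain.

### 1.2 New results

**Theorem 1.** *For every $h$ and $\Delta$ there are a constant $C$ and a polynomial-time algorithm with the following property. Given a graph $G$ with maximum degree at most $\Delta$ and no $K_h$ minor, the algorithm finds a drawing with at most $C\cdot\mathrm{cr}(G)$ crossings whose planarization has treewidth at most $C\cdot\mathrm{tw}(G)$.*

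For bounded degree, branchwidth and carving width are within constant factors of treewidth, so the theorem applies to them too. The degree bound is necessary for the width guarantee, by Eppstein's example. We do not determine whether it is necessary for the crossing guarantee, and we do not optimize $C$.

The graph minor structure theorem builds $G$ from apex vertices, clique-sums, surfaces, and vortices. Sections 2–5 show that each of these costs only a constant factor relative to the optimum. Section 6 combines them, and Section 7 bounds the treewidth of the result.

## 2 Apex vertices and extra edges

Let $u,v$ be vertices of a connected planar graph $A$, and let $d$ be their minimum distance over all embeddings of $A$. We use two known facts. An embedding attaining $d$ can be found in polynomial time [14]. Also, by the min–max formulas of Cabello and Mohar [2], $A-u-v$ contains $k$ disjoint cycles, with $d=O(k+1)$, each separating $u$ from $v$ in *every* embedding of $A$. We apply these facts to a planarization.

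**Lemma 1.** *Let $F$ be a set of $O(1)$ edges of $G$. From a drawing of $G-F$ with $c$ crossings, we can find a drawing of $G$ with $O(c+\mathrm{cr}(G))$ crossings.*

*Proof.* It suffices to add one edge $uv$, and we may assume that $G-uv$ is connected. Let $A$ be the given planarization. Re-embed $A$ optimally and insert $uv$ with $d$ crossings. We must bound $k$.

The $k$ cycles are nested in the original embedding of $A$. Number them $Q_1,\dots,Q_k$ from $u$ to $v$. Let $A_i$ be the subgraph between $Q_{i-1}$ and $Q_{i+1}$, including both. Suppose that $A_i$ contains no dummy vertex, so that it is a subgraph of $G$. Suppose also that none of its edges is crossed in a fixed optimal drawing of $G$.

The bridges of $Q_i$ in $A_i$ have the same attachments as its bridges in $A$. In a planar graph, an assignment of bridges to the two sides of a cycle is realizable exactly when overlapping bridges get opposite sides. Since $Q_i$ separates $u$ from $v$ in every embedding of $A$, it therefore separates $Q_{i-1}$ from $Q_{i+1}$ in the optimal drawing. But $G$ has a path from $Q_{i-1}$ through $uv$ to $Q_{i+1}$ that avoids the vertices of $Q_i$. This path must cross $Q_i$, a contradiction.

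So every $A_i$ contains a dummy vertex or an edge crossed in the optimal drawing. Each of these lies in at most three $A_i$, giving $k=O(c+\mathrm{cr}(G)+1)$. ∎

The case $c=0$ recovers the known result that nearly planar graphs are approximable [6, 4].

## 3 Trees of small cuts

We first show that crossing numbers are roughly additive across narrow sets. In a family of sets, any two of which are nested or disjoint, the *children* of a member are the maximal members properly contained in it.

**Lemma 2.** *Let $X_1,\dots,X_m$ be such a family of vertex sets. For each $i$, let $G_i$ be a subgraph of $G$ in which the edges not inside $X_i$ form $O(1)$ threads, as do the edges inside each child of $X_i$. From a drawing of $G$ with $c$ crossings, we can find drawings of the $G_i$ with $O(c+m)$ crossings in total.*

*Proof.* Let $c_i$ count the crossings whose two edges are inside $X_i$ but not both inside one child. Let $e_i$ count the crossed edges inside $X_i$ but inside no child, and let $d_i$ count the children. Then $\sum c_i\le c$, $\sum e_i\le 2c$, and $\sum d_i\le m$.

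Take the induced drawing of $G_i[X_i]$. Within each child, remove self-crossings of threads. Whenever two of its threads cross twice, exchange their arcs between the crossings. This adds no crossings with other edges and leaves $O(1)$ among the threads of each child. The drawing now has $O(c_i+d_i)$ crossings.

Insert the remaining $O(1)$ threads one at a time along shortest curves. The original curve of such a thread crosses only the $e_i$ crossed edges, the $O(d_i)$ threads inside children, and the threads already inserted. The current crossings divide these into $O(c_i+e_i+d_i+1)$ arcs. Each arc has a single face on each side, so the curve can be shortcut to cross each arc at most once. Hence $G_i$ receives $O(c_i+e_i+d_i+1)$ crossings. Sum over $i$. ∎

A *tree partition* of $G$ is a tree whose nodes carry disjoint, possibly empty, sets covering $V(G)$. The *sides* of a node are the vertex sets carried by the subtrees left when that node is removed. We require every side to be narrow.

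**Lemma 3.** *Given a tree partition of $G$ and a subgraph $P$, we can find subgraphs $G_1,\dots,G_m$ and nodes $t_1,\dots,t_m$ with the following properties.*

*(a) $G_i$ contains every edge that is not inside a side of $t_i$. For each side $Y$, the graph $G_i[Y]$ is nearly planar. Any two ends of edges of $\delta(Y)$ that are joined by a path in $P[Y]$ are joined by such a path in $G_i$.*

*(b) From drawings of the $G_i$ with $O(\mathrm{cr}(G_i))$ crossings each, we can find a drawing of $G$ with $O(\mathrm{cr}(G)+1)$ crossings.*

We take $P=G$ unless stated otherwise.

*Proof.* Whenever we trim a set $X$, we use a forest that extends a spanning forest of $P[X]$. This preserves connections between ends of boundary edges, both in $G$ and in $P$.

Root the tree at a node that carries a vertex, and let $X_t$ be the set carried by the subtree of $t$. Fix a constant $M$. Visit the nodes from the leaves upward, maintaining a subgraph $G'$, initially $G$. If $t$ is the root or $\mathrm{cr}(G'[X_t])\ge M$, which can be tested exhaustively, *select* $X_t$. To do so, output the graph $G_i$ obtained from $G'$ by trimming the complement of $X_t$, and then trim $X_t$ in $G'$. Each side of $t$ is either trimmed in $G_i$ or has crossing number below $M$ there. This proves (a).

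Lemma 2 gives $\sum\mathrm{cr}(G_i)\le K(\mathrm{cr}(G)+m)$, with $K$ independent of $M$. The left side is at least $M(m-1)$. Taking $M=2K$, both $m$ and $\sum\mathrm{cr}(G_i)$ are $O(\mathrm{cr}(G)+1)$.

For (b), call the components of $G[X]$, for selected $X$, *pieces*. For a piece $A$, take the component of $G$ containing it. Form $H_A$ from this component by contracting each maximal smaller piece within $A$ and each component of $G-A$.

Consider the smallest selected set of which $A$ is a component, and its output $G_i$. This graph contains all edges of $H_A$, and preserves the connections within each contracted set. So pulling turns its drawing into a drawing of $H_A$. For each $i$, only $O(1)$ of these pieces have nonempty boundary, and the others use disjoint parts of $G_i$. The drawings of the $H_A$ therefore have $O(\mathrm{cr}(G)+1)$ crossings in total.

Assemble them from the largest pieces down. Suppose $A$ is a contracted vertex of the current drawing. For each component $B$ of $G-A$ adjacent to $A$, restrict the current drawing to the part representing $B$ and the vertex $A$. Removing a small neighborhood of $A$ from the sphere leaves this part drawn in a disk. Put this disk in place of the vertex $B$ of $H_A$, and reconnect the $O(1)$ boundary edges in an annulus.

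No existing crossing is duplicated. Each of the $O(m)$ pieces with nonempty boundary adds $O(1)$ crossings. ∎

**Corollary 1.** *Graphs given with a tree partition in which every node has $O(1)$ nonempty sides, and carries a nearly planar induced subgraph, are approximable.*

*Proof.* Every $G_i$ is nearly planar. ∎

Subgraphs with at most three attachments can be inserted with no additive cost. The *attachments* of a subgraph $J$ are the vertices that it shares with the rest of $G$. A *spider* is a subdivided star whose leaves are these attachments; for two attachments, it is a path. A spider is *inner* if it lies in $J$, and *outer* if it meets $J$ only in its leaves.

**Lemma 4.** *Suppose we are given edge-disjoint nearly planar subgraphs of $G$, each with two or three attachments, an inner spider, and an outer spider. Let $G'$ result from replacing each subgraph by its inner spider. From a drawing of $G'$ with $c$ crossings, we can find a drawing of $G$ with $O(c+\mathrm{cr}(G))$ crossings.*

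*Proof.* Let $J^+$ be the union of a subgraph $J$ and its outer spider. If an optimal drawing of $G$ crosses no edge of $J$, the spider lies in one face of $J$, and $J^+$ is planar. So at most $2\,\mathrm{cr}(G)$ of the graphs $J^+$ are nonplanar. Lemma 2, applied to the sets of non-attachment vertices of those $J$, gives $\sum\mathrm{cr}(J^+)=O(\mathrm{cr}(G))$.

Draw each $J^+$ by Lemma 1, and pull the attachments along the outer spider toward its center. This draws $J$ in a disk with its attachments on the boundary. Place that disk, reflected if necessary, at the center of the inner spider in the drawing of $G'$. Extend the $O(1)$ edges at each attachment along the corresponding leg. ∎

A connected graph $Q$ has a tree-decomposition into its blocks and their triconnected components, with adjacent bags sharing at most two vertices. Triangulate the components that are cycles, root the tree, and assign each vertex to its highest bag. We call this tree partition the *Tutte partition*.

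A node is *small* if its bag has at most three vertices; it then has $O(1)$ nonempty sides. Otherwise it is *rigid*, and its bag $B$ is the vertex set of a 3-connected graph $K$ with two standard properties:

- Vertices adjacent in $Q[B]$ are adjacent in $K$. Each component of $Q-B$ lies in one side, and its neighbors are one vertex or two adjacent vertices of $K$.
- $Q$ contains a subdivision of $K$, with branch vertices $B$, that meets each side in at most one path. The interior of this path avoids $B$.

By Lemma 3(a), a graph $G_i$ belonging to a rigid node also contains such a subdivision, within $P$, provided that $P$ contains all cycles of $Q$. The resulting reduction is similar to one in [6].

**Lemma 5.** *A family closed under edge deletion is approximable if its members that are subdivisions of 3-connected graphs, ignoring isolated vertices, are approximable.*

*Proof.* Apply Lemma 3 to the Tutte partition. At a small node, $G_i$ is nearly planar. At a rigid node, let $S\subseteq G_i$ be the subdivision of $K$. The blocks of $G_i$ not containing $S$ are nearly planar. The block containing $S$ is a union of nearly planar subgraphs, one attached to the ends of each edge of $K$. The subdivision $S$ supplies both spiders for each. Draw $S$ and apply Lemma 4. ∎

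## 4 Surfaces

Let $P$ be embedded, not necessarily cellularly, in a surface $\Sigma$ of bounded genus other than the sphere. For computation, we subdivide the faces into disks by auxiliary edges that do not contribute to length. A closed curve is *essential* if it crosses some closed curve an odd number of times. A shortest essential curve $\gamma$ can be found as a simple cycle of the dual graph [16, Section 4.3]. Let $a$ be its length.

Cut along $\gamma$ and close the one or two resulting holes by disks, called *caps*. This gives a surface $\Sigma'$ of smaller Euler genus, in which each cut edge has two loose ends. Let $\ell$ be the distance between the caps, or zero if there is only one cap.

Any two points of $\gamma$ are joined along it by an arc of length at most $a/2$. This has two consequences, observed for orientable surfaces in [5].

1. If there are two caps, then $\ell\ge a/2$. Indeed, a curve between them closes up along $\gamma$ to an essential curve.
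2. Every essential curve of $\Sigma'$ has length at least $a/2$. Indeed, it crosses some closed curve avoiding the caps an odd number of times. Either it avoids the caps itself, or one of its arcs outside them has this odd crossing number and closes up to an essential curve of $\Sigma$.

The next bound uses a cylinder with return paths, a configuration related to those in [3, 5].

**Lemma 6.** *There is a constant $a_0$ such that, if $a\ge a_0$, then $\mathrm{cr}(P)=\Omega(a^2+a\ell)$ and $\mathrm{tw}(P)=\Omega(a)$.*

*Proof.* Suppose first that $\gamma$ is one-sided. Let $N$ be a regular neighborhood of the union of the closed faces within distance $a/5$ of $\gamma$. In mod 2 homology, every closed curve in $N$ is a sum of copies of $\gamma$ and of curves that leave $\gamma$ along a shortest route, pass an edge or vertex, return along a shortest route, and close up along $\gamma$. The latter have length at most $2a/5+O(1)+a/2<a$, so they are inessential.

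Thus the intersection form of $N$ has rank one, and capping its holes gives a projective plane. Keep the edges bounding the chosen faces. A noncontractible curve in this projective plane crosses $\gamma$. It either stays in the chosen faces and has length at least $a$, or leaves them and has length at least $a/5$. Since degrees are bounded, the face-width is $\Omega(a)$. Projective-planar graphs of large face-width $r$ have crossing number $\Omega(r^2)$ [11] and treewidth $\Omega(r)$ [17], as required.

Now suppose that $\gamma$ is two-sided, and let $\pi$ be a shortest curve between the caps. For $0\le t<\ell$, consider the edges separating faces at distances $t$ and $t+1$ from the first cap. They form a subgraph with even degrees, and $\pi$ crosses exactly one of them. Choose a cycle of this subgraph through that edge. It is essential in $\Sigma$, and cycles whose levels differ by more than the maximum degree are disjoint.

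Disjoint noncontractible cycles belong to $O(1)$ homotopy classes, and those in one class lie in order along a cylinder [16, Section 4.2]. We obtain a cylinder with $q=\Omega(\ell)$ disjoint essential cycles.

Any two of these cycles are joined by $\Omega(a)$ disjoint paths within the cylinder between them, and also by $\Omega(a)$ disjoint paths outside it. To see this, note that an edge cut separating them in either region is dual to a system of closed curves homologous to one of the cycles. It therefore has at least $a$ edges. Bounded degree and Menger's theorem give the paths.

Choose $s=\Theta(a)$, with $3\le s\le q/3$, so that $s$ such paths always exist. Group consecutive cycles into $\lfloor q/3s\rfloor$ *windows* of $3s$ cycles each. We claim that every drawing of $P$ has $\Omega(s^2)$ crossings on edges in the cylinder of each window.

Fix $s$ disjoint paths across this cylinder. Also fix $s$ disjoint paths joining its $s$th and $(2s+1)$st cycles outside the cylinder between those two. Choose the following uniformly and independently:

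- cycles $Q'$, $Q$, $Q''$ from the first, middle, and last third of the window;
- an ordered triple of distinct paths $V_1,V_2,V_3$ from the first family;
- a path $W$ from the second family.

Let $\Gamma$ be the open cylinder between $Q'$ and $Q''$. Shorten each $V_i$ to a path crossing $\Gamma$. Shorten $W$ to a path from $Q'$ to $Q''$ avoiding $\Gamma$. The $V_i$ divide $\Gamma$ into three sectors. Since $Q$ separates the ends of $\Gamma$, it has a subpath $Q_{jk}$ across the sector between $V_j$ and $V_k$.

Map the vertices of $K_5$ to vertices $p'\in Q'$ and $p''\in Q''$, and to inner vertices $x_i$ of $V_i$. Map its edges to walks as follows:

| Edge | Subgraph containing its walk |
|---|---|
| $p'x_i$ | $(Q'\cup V_i)-V(Q'')$ |
| $p''x_i$ | $(Q''\cup V_i)-V(Q')$ |
| $x_jx_k$ | $(V_j\cup Q_{jk}\cup V_k)-V(Q'\cup Q'')$ |
| $p'p''$ | $Q'\cup W\cup Q''$ |

Disjoint edges of $K_5$ get vertex-disjoint walks, made from disjoint subsets of our seven random objects. By the Hanani–Tutte theorem, two such walks cross in the drawing. A fixed crossing lies on two different random objects with probability $O(1/s^2)$, and every object except $W$ lies in the window. This proves the claim.

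The windows are disjoint, so $\mathrm{cr}(P)=\Omega(qs)=\Omega(a\ell)$, where $\ell\ge a/2$. Finally, the unions of one cycle of a window with one of the paths across it form a bramble of order $s$. Hence $\mathrm{tw}(P)=\Omega(a)$. ∎

A *patch* is a drawing in a closed disk in which any two boundary points are joined, within the disk, by a curve of length $O(1)$. It may have many crossings. We adapt the cut-and-reconnect method of [5] to allow patches.

**Lemma 7.** *Let $G$ be drawn with $c$ crossings on a surface of bounded genus, as the union of an embedded graph $P$ and $O(1)$ disjoint patches. Suppose the patches meet $P$ only at vertices on their boundaries. Then we can draw $G$ in the plane with $O(c+\mathrm{cr}(G))$ crossings.*

*Proof.* Repeatedly cut along a shortest essential curve, measuring length only in what remains of $P$. After $O(1)$ cuts the surface is a sphere. Let $a_j,\ell_j$ be the parameters of the $j$th cut.

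Treat each patch as a single dual vertex, so that a cutting curve passes through it at most once. Route this passage along an arc of length $O(1)$ in the patch. The two resulting parts are again patches, and the $j$th cut severs $a_j+O(1)$ edges.

If $g$ is the initial Euler genus, call a cut *short* if $a_j<2^ga_0$. Delete the $O(1)$ edges of $G$ severed by short cuts. We restore them at the end by Lemma 1.

Immediately after cut $j$, corresponding loose ends have distance at most $\ell_j$ in $P$. A later cut $i$ increases a distance by at most $\ell_i$, because we can replace the part of a curve between its first and last meetings with that cut by a route between the caps. A curve need visit each patch only once. So the final distance in the whole drawing is at most $\sum_{i\ge j}\ell_i+O(1)$.

Reconnect the remaining pairs of loose ends one at a time along shortest curves. Each new curve increases any distance by at most one, since another curve can follow it between their first and last meetings.

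If cut $j$ is not short, then $a_i\ge 2^{-g}a_j\ge a_0$ for all $i\ge j$. The number of new crossings is therefore
$$O\Bigl(\sum_{i:\,a_i\ge a_0}(a_i\ell_i+a_i^2)\Bigr).$$
At every stage, what remains of $P$ is a subgraph of a subdivision of $G$. By Lemma 6, the sum is $O(\mathrm{cr}(G))$. ∎

## 5 Vortices

An optimal drawing need not keep a vortex inside its face. The next lemma lets us move it there.

A *ring* is a graph $R$ with a cycle $C$ and *terminals* $w_1,\dots,w_N$ in order on $C$, where $N\ge3$, subject to one condition. Let $C_i$ be the path of $C$ from $w_i$ up to but excluding $w_{i+1}$, with indices taken cyclically. For every $i<N$, some $O(1)$ edges must separate $C_1\cup\dots\cup C_i$ from the rest of $C$ in $R$.

A *roof* is a tree $U$ that meets $R$ exactly in its leaves $w_1,\dots,w_N$. Each of its edges must lie on at most two of the paths $U_i$ joining $w_i$ to $w_{i+1}$. This holds whenever $U\cup C$ has a plane embedding in which $C$ bounds a face.

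**Lemma 8.** *From a drawing of $R\cup U$ with $c$ crossings, we can draw $R$ as a patch with $O(c+1)$ crossings and with the terminals in order on its boundary.*

*Proof.* Components missing $C$ can be placed in separate small disks, so assume that $R$ is connected. For $0<i<N$, consider the sets that meet $V(C)$ in exactly $V(C_1\cup\dots\cup C_i)$. Among those with minimum boundary in $R$, let $S_i$ be the smallest. Put $S_0=\emptyset$ and $S_N=V(R)$.

The sets $S_i$ are narrow in $R$, and submodularity of cuts makes them nested. By minimality, every component of $R[S_i]$ or $R-S_i$ meets $C$. Hence both graphs are connected. Let $Y_i=S_i\setminus S_{i-1}$.

Mark $i$ if $i=1$, if an edge with an end in $Y_i$ is crossed, or if $U_i$ is crossed. There are $O(c+1)$ marks. A *segment* is either a marked $Y_i$, or the union of the $Y_i$ over a maximal run of unmarked indices.

We draw each segment $X$ in its own disk. Its terminals will lie in order on the upper boundary, and the edges of $\delta_R(X)$ will run out to the lower boundary.

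For a marked segment, its complement in $R\cup U$ is connected. Trim this complement and apply Lemma 2 to all marked segments together. In each resulting drawing, contract the complement to a vertex and pull the single terminal toward that vertex along its roof edge. Removing a neighborhood of the vertex gives the disk drawing. These drawings have $O(c+1)$ crossings in total.

Now let $X=Y_i\cup\dots\cup Y_j$ be a run. The graph $R-X$ is connected, using the last edge of $C$ if $j<N$. Contract it to a vertex $y$. Contract the inner vertices of $U_i,\dots,U_j$ to a vertex $z$, keeping the edges from $z$ to $w_i,\dots,w_j$ and discarding the rest of $U$. The result is planar, because neither these paths nor the edges at $X$ were crossed.

The vertex $z$ lies on one side of the cycle $yC_i\cdots C_jy$, so its edges have the order of the terminals. Follow the path $zw_iy$, starting in the angle at $z$ between $w_j$ and $w_i$. This gives a curve to $y$ that crosses only $O(1)$ edges, all incident with $w_i$. Pull $y$ along it. Then remove a disk containing $y$ and $z$, and move the terminals to its boundary. We obtain the required drawing with $O(1)$ crossings, each involving an edge of $\delta_R(X)$.

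Deleting $\delta_R(X)\cup\delta_R(S_p)$ from this drawing removes all crossings and separates the terminals up to $w_p$ from the later ones. So the gap between $w_p$ and $w_{p+1}$ is joined to the lower boundary by a curve of length $O(1)$.

Place the segment disks in order along the boundary of one large disk. Route the edges between segments through a channel running past their lower boundaries, much as in Eppstein's construction for cutwidth [10]. Only $O(1)$ edges pass between consecutive segments, so each segment adds $O(1)$ crossings. Every boundary point reaches the empty region beyond the channel by a curve of length $O(1)$. Thus the drawing is a patch. ∎

We use the following form of vortex. Let $D$ be a closed disk meeting an embedded graph $P$ only at vertices $u_1,\dots,u_r$, in order on its boundary. A *vortex* on $D$ is a graph whose vertices are partitioned into sets $Z_1,\dots,Z_r$ such that:

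- $Z_j\cap V(P)=\{u_j\}$;
- each $Z_j$ induces a nearly planar graph;
- each $Z_1\cup\dots\cup Z_j$ is narrow in the vortex.

Different vortices are disjoint and have disjoint disks.

**Lemma 9.** *Graphs given as a plane graph $P$ with one vortex are approximable.*

*Proof.* For $X\subseteq V(P)$, let $\widehat X$ be the union of $X$ and all $Z_j$ with $u_j\in X$. We use the following observation.

$(*)$ Suppose $X$ is narrow in a connected plane graph that contains every $u_j$ and avoids the interior of $D$. Then $\widehat X$ is narrow in the vortex.

Indeed, the boundary walk of the face containing $D$ visits the $u_j$ in order and uses each edge at most twice. So membership in $X$ changes only $O(1)$ times along their sequence.

Join the components of $P$ by new edges outside $D$, obtaining a connected plane graph $Q$ of bounded degree in which the new edges are cut edges. Take the Tutte partition of $Q$ and carry each $Z_j$ with $u_j$. By $(*)$, this is a tree partition of $G$. Apply Lemma 3 with the subgraph $P$. At a small node, $G_i$ is nearly planar.

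At a rigid node, $G_i\cap P$ contains a subdivision $S$ of a 3-connected plane graph $K$ with vertex set $B$. Let $C$ bound the face of $S$ containing the interior of $D$, and let $w_1,\dots,w_N$ be its branch vertices. Facial cycles of $K$ are induced and nonseparating. Hence $S$ contains a tree $U$ outside this face that meets $C$ exactly in its leaves $w_1,\dots,w_N$.

Let $T_j$ consist of $w_j$ and the components of $Q-B$ whose neighbor set is $\{w_j\}$ or $\{w_j,w_{j+1}\}$. Put $T=\bigcup T_j$, and let $R$ be the subgraph of $G_i$ induced by $\widehat T$.

Every vertex $u_j$ belongs to $T$. If it is in $B$, it is one of the terminals. Otherwise, its component of $Q-B$ either meets $C$ or lies in the face, and in both cases the neighbors of that component are on $C$. Thus $R$ contains all vortex edges of $G_i$. The other edges of $G_i$ are embedded outside the face and meet $R$ only at terminals.

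The graph $Q[T]$ is connected. Each cyclic interval of the sets $T_j$ is narrow in it, as is each of the components used to form them. By $(*)$, $R$ is a ring with roof $U$. Each $\widehat T_j$ induces a nearly planar subgraph of $G_i$, since it consists of $O(1)$ nearly planar parts joined by $O(1)$ edges.

Use $U$ itself as a tree partition of $R\cup U$. Its inner vertices carry themselves, and its leaf $w_j$ carries the vertices of $R$ in $\widehat T_j$. Corollary 1 draws $R\cup U$ with $O(\mathrm{cr}(G_i))$ crossings. Lemma 8 converts this drawing to a patch, which we place in the face bounded by $C$. This draws $G_i$ with $O(\mathrm{cr}(G_i)+1)$ crossings. ∎

**Lemma 10.** *Graphs given as a graph $P$ embedded in a surface of bounded Euler genus $g$, with a bounded number $k$ of vortices, are approximable.*

*Proof.* Use lexicographic induction on $(g,k)$, allowing the other constants to grow. Lemma 7 handles $k=0$, and Lemma 9 handles $(g,k)=(0,1)$. Call a curve *short* if its length in $P$ is at most $5\Delta$, where $\Delta$ bounds the degree. We apply two standard reductions, restoring the deleted edges by Lemma 1.

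First, suppose a short curve joins two vortex disks. Take a minimal such arc, delete the edges it crosses, and merge the disks along it. Concatenating suitable cyclic shifts of their partitions gives one vortex.

Second, consider a short simple closed curve that meets the vortex disks in at most one arc in total. Call it *trivial* if it bounds a disk containing no whole vortex disk. If it is nontrivial, cut along it and cap the holes. Delete the edges it crosses and the $O(1)$ edges between the two parts of any divided vortex. Each resulting surface has smaller genus, or the same genus and fewer vortices.

Suppose the first reduction does not apply. For a vortex disk $D$, let $B_0$ be the closure of the face $F$ of $P$ containing its interior. Let $B_1$ be the union of the closed faces meeting $B_0$. The sets $B_1$ of different vortices are disjoint.

Grow a shortest-path tree in the dual from $D$, treating $D$ as one dual vertex. After being pushed off vertices, every loop in $B_1$ is a product of short fundamental loops of this tree, which avoid the other vortex disks. Test these loops for the second reduction. If it never applies, every loop in $B_1$ is contractible in the surface with the other vortex disks removed.

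Filling in the holes enclosed by these loops turns $B_0$ and $B_1$ into nested disks, bounded by disjoint cycles $C$ and $C'$ of $P$ (compare [16, Section 5.5]). The larger disk contains no other vortex. Consequently, the larger disks of different vortices are disjoint.

Let $A$ be the component of $P-V(C)$ containing $C'$, and let $\Phi$ be the face of $A$ containing $C$. Let $R$ consist of the vortex and the subgraph of $P$ induced by the vertices in $\Phi$. All edges leaving $R$ join $C$ to $A$. Take their ends on $C$ as the terminals $w_1,\dots,w_N$.

We may assume $N\ge3$, since otherwise a curve just inside the boundary of $\Phi$ allows the second reduction. One edge from each terminal to $A$, together with a tree in the boundary of $\Phi$, gives a roof $U$.

To see that $R$ is a ring, join $w_1$ to $w_{i+1}$ by a path in $U$, and also by an arc in $F$ passing through $D$ at most once. The resulting closed curve separates the two arcs of $C$. It meets $R\cap P$ only at the two terminals, and divides the vertices $u_j$ into at most two cyclic intervals. Deleting the edges at these terminals and the vortex edges between these intervals gives the required cut.

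Lemma 9 draws $R\cup U$ with $O(\mathrm{cr}(G))$ crossings. By Lemma 8, we can replace $R$ by a patch in the disk bounded by $C$. Do this for every vortex and apply Lemma 7. ∎

## 6 Excluded minors

We use the structure theorem of Robertson and Seymour [18] in the form of [9, Theorem 4]. The decomposition can be found in polynomial time [8, 13, 12]. The *torso* of a bag is its induced subgraph, with its intersection with each neighboring bag made into a clique.

**Structure theorem.** *For fixed $h$, every graph with no $K_h$ minor has a rooted tree-decomposition in which each bag $V_t$ has a subset $A_t$ of size $O(1)$ satisfying the following conditions.*

1. *$A_t$ contains the intersection of $V_t$ with its parent bag.*
2. *The torso minus $A_t$ is the union of a graph $P_t$, embedded in a surface of bounded genus, and $O(1)$ disjoint graphs. Each of the latter meets $P_t$ in vertices $u_1,\dots,u_r$ lying in order around its own otherwise empty disk. It has a path-decomposition of bounded width whose $j$th bag contains $u_j$, for $j=1,\dots,r$.*
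3. *For each child $t'$, the set $(V_t\cap V_{t'})\setminus A_t$ lies in one bag of these path-decompositions, or in a vertex, edge, or facial triangle of $P_t$.*

*Proof of the crossing bound in Theorem 1.* Assign each vertex to its highest bag. Adjacent bags share $O(1)$ vertices, so this is a tree partition. By Lemma 3, it suffices to draw a graph $G_i$ in which all sides of a node $t$ are nearly planar.

By Lemma 1, we may delete the edges at $A_t$. This detaches the parent side. We also detach the $O(1)$ child sides attached to triangular faces that contain one of the disks. Detached sides are drawn separately.

Turn each path-decomposition into a vortex. Put $u_j$ in $Z_j$, and put every other vertex in the part indexed by its first bag. Put each child side attached within a bag into the part indexed by one such bag. Each $Z_j$ consists of $O(1)$ vertices and $O(1)$ sides, so it induces a nearly planar graph. Every vortex edge leaving $Z_1\cup\dots\cup Z_j$ has an end in bag $j$, so there are $O(1)$ such edges.

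Group the remaining sides by the vertex, edge, or triangle to which they attach. Each group, with its boundary edges, is a nearly planar graph that we call a *cell*. It has at most three attachments, which lie on an empty disk of the surface. These disks can be chosen with disjoint interiors.

The family of graphs consisting of an embedded graph, $O(1)$ vortices, and such cells is closed under edge deletion. By Lemma 5, we may assume that our graph is a subdivision of a 3-connected graph. If one cell contains all branch vertices, the graph is nearly planar. A cell with no branch vertex apart from its attachments consists of paths between them, and embeds in its disk.

Every other cell has a branch vertex in its interior and one outside it. Three internally disjoint paths between these vertices pass through its three attachments, giving an inner and an outer spider. Replace these cells by their inner spiders, embedded in their disks. Lemma 10 draws the resulting graph, and Lemma 4 restores the cells. ∎

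## 7 Treewidth

We now show that the same drawing has low width. The main tool controls the effect of adding curves.

**Lemma 11.** *Let a plane graph $A'$ contain a subdivision of a plane graph $A$. Suppose that every distance relative to $A'$ exceeds the corresponding distance relative to $A$ by at most $q$. Then $\mathrm{tw}(A')=O(\mathrm{tw}(A)+q+1)$.*

*Proof.* The graph $A'$ contains a wall of side length $t=\Omega(\mathrm{tw}(A'))$ [19]. A central subwall with one third of this side length lies in a four-sided disk whose opposite sides have distance $\Omega(t)$ relative to $A'$. Relative to $A$, their distance is at least $d=\Omega(t)-q$.

By planar duality and bounded degree, each pair of opposite sides is joined within the disk by $\Omega(d)$ disjoint paths of a subdivision of $A$. Every path of one family meets every path of the other. Their pairwise unions form a bramble of order $\Omega(d)$, so $d=O(\mathrm{tw}(A)+1)$. ∎

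*Proof of the width bound in Theorem 1.* Assume $G$ has an edge. Call the treewidth of a drawing's planarization its *width*. Our reductions are nested to bounded depth, and they start from crossing-free drawings of subgraphs of $G$. It therefore suffices to check that each construction, given drawings of width at most $w$, produces width $O(w+\mathrm{tw}(G))$. The constructions use four kinds of operation.

*Local changes.* These are deleting edges, exchanging arcs, pulling, and routing $O(1)$ edges alongside each existing edge. Up to subdivision, they replace each vertex of the planarization by $O(1)$ vertices and preserve adjacency between the resulting groups. They multiply the width by $O(1)$.

*Adding shortest curves.* Each such curve increases distances by at most one, so Lemma 11 applies. Lemmas 1 and 2 add $O(1)$ curves to a drawing. Lemma 7 adds $O(1+\max a_j)$ curves, which is $O(\mathrm{tw}(G))$ by Lemma 6.

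*Gluing.* Lemmas 3 and 4 join drawings in a tree pattern, and Lemma 8 joins them in a chain. Each junction has $O(1)$ edges and crossings. Subdivide its edges and merge its vertices into one. What remains consists of the locally changed input planarizations, each with $O(1)$ vertices identified, joined at cut vertices or along a path. Its treewidth is $O(w+\mathrm{tw}(G))$. Undoing the merges costs a constant factor.

*Inserting patches.* Lemmas 7 and 9 combine a plane graph $A$, which is a subgraph of a subdivision of $G$, with $O(1)$ patches. Add the patch boundaries to $A$. Distances grow by $O(1)$, so the resulting graph has treewidth $O(\mathrm{tw}(G))$ by Lemma 11.

Let $w_1,\dots,w_N$ be the vertices shared by $A$ and a patch, in boundary order. The short curves of the patch give a cut of size $O(1)$ between each prefix of this sequence and the rest. Choose nested minimum cuts, as in Lemma 8. They partition the planarization of the patch into sets $Y_i$ containing $w_i$. Let $E_i$ be the set of ends of the edges in the two cuts next to $Y_i$.

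Take a tree-decomposition of $A$ with the patch boundaries added, and add $E_i$ to every bag containing $w_i$. A vertex of $Y_j$ belongs to $E_i$ either for no index $i$, or for an interval of indices containing $j$. Since consecutive $w_i$ are adjacent, its bags form a connected subtree. For each $i$, attach a decomposition of $Y_i$ at a bag containing $w_i$, with $E_i\cup\{w_i\}$ added to all its bags. This is a tree-decomposition of the union, of width $O(w+\mathrm{tw}(G))$. ∎
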